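\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\finedimo}{{\hfill\hbox{$\square$}\vspace{2pt}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\Nt}{\widetilde{N}}

\begin{document}

\title{Excess volume, ideal triangulations and Mom-structures of
hyperbolic $3$-manifolds with geodesic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent By a theorem of Miyamoto, an orientable finite-volume
hyperbolic $3$-manifold $N$ with non-empty geodesic boundary has
non-negative \emph{excess} $E(N)=\vol(N)+v_8\chi(N)$. We show that the
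J{\o}rgensen--Thurston theory holds with the excess in place of the
volume, with constants independent of the topology of the boundary.
After drilling at most $E(N)/3.5$ arcs, $N$ splits into regular ideal
octahedra and a core of volume at most $10^5E(N)$. The excesses of all
such manifolds form a well-ordered set of type $\omega^\omega$, whose
positive elements are at least $1/50$. For compact boundary we prove a
form of the hyperbolic complexity conjecture: up to universal factors,
$E(N)$ is the least number of edges in an ideal triangulation of a
manifold having $N$ as a Dehn filling. In particular, $N$ has an
internal protoMom-structure with $O(E(N))$ $1$-handles.
\end{abstract}

\section*{Introduction}

The subject of this paper is the relation between volume and
topological complexity for hyperbolic $3$-manifolds with totally
geodesic boundary. In the closed and cusped cases, J{\o}rgensen and
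Thurston~\cite{Th} proved that the volumes form a well-ordered set of
type $\omega^\omega$, and that a manifold of volume $V$ is a Dehn
filling of one made of $O(V)$ tetrahedra (see also~\cite{KR}). The
\emph{hyperbolic complexity conjecture} of Thurston, Hodgson--Weeks and
Matveev--Fomenko asks for precise forms of the principle that manifolds
of low volume are fillings of manifolds of small complexity. Gabai,
Meyerhoff and Milley~\cite{Mom1,Mom2} obtained one through their
Mom-structures. Guided by the census of manifolds with geodesic
boundary, Pervova~\cite{Pe} suggested that these should behave
similarly. She introduced \emph{protoMom-structures} for this purpose
and worked out their combinatorics, leaving the link with the volume
aside.

The difficulty with the boundary is that, when its genus is large,
neither the volume nor the complexity can be small. An ideal
triangulation of $N$ has more than $-\chi(N)$ tetrahedra, and
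Miyamoto~\cite{Mi} proved that
$$E(N):=\vol(N)+v_8\,\chi(N)\ \geqslant\ 0,$$
where $v_8=3.6638\ldots$ is the volume of the regular ideal octahedron,
with equality precisely when $N$ is made of such octahedra. A bound
$O(\vol(N))$ on the complexity therefore does not distinguish the
smallest manifolds of a given genus from those twice as large. The
manifolds of least volume are known in each genus~\cite{KM,Mi}. Just
above the minimum, the general results we know of are those of DeBlois
and Shalen~\cite{DS1,DS2} for genus $2$: a compact manifold of volume at
most $2v_8$ then has Heegaard genus at most $4$.

We show that the whole theory becomes uniform in the genus once the
volume is replaced by the \emph{excess} $E(N)$. Our first result
(Theorem~\ref{structure:thm}) describes the manifolds of given excess:
after drilling at most $E(N)/3.5$ arcs, $N$ splits along geodesic ideal
triangles into regular ideal octahedra and a core of volume at most
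$10^5E(N)$. We deduce that the excesses of all the manifolds, of all
genera at once, form a well-ordered set of type $\omega^\omega$
(Theorem~\ref{order:thm}). Miyamoto's inequality turns out to have a
gap, namely $E(N)=0$ or $E(N)\geqslant1/50$
(Corollary~\ref{gap:cor}), and the least volume in genus $g$ is
separated from the next one by an amount independent of $g$
(Corollary~\ref{uniform:cor}). These results also apply to the guts of
an incompressible surface in a closed hyperbolic manifold, whose volume
bounds that of the manifold from below~\cite{AST}.

We then turn to the complexity conjecture. For $N$ with compact
geodesic boundary, toric cusps being allowed, let $e(N)$ be the least
number of \emph{edges} in an ideal triangulation of a hyperbolic
manifold having $N$ as a Dehn filling. Theorem~\ref{edges:thm} states
that
$$E(N)/v_8\ \leqslant\ e(N)\ \leqslant\ C\,E(N)$$
for a universal constant $C$. The corresponding number of tetrahedra is
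$-\chi(N)+e(N)$, so the part of the volume forced by the boundary
accounts exactly for the part of the complexity forced by the boundary.
It follows that $N$ has an internal protoMom-structure whose number of
$1$-handles is $O(E(N))$, whatever the genus
(Corollary~\ref{mom:cor}). This is a form of the link between low
volume and small Mom-structures expected in~\cite{Pe}.

All the proofs rest on a local version of Miyamoto's inequality
(Theorem~\ref{ineq:thm} and Proposition~\ref{core:prop}). The idea of
cutting Voronoi cells into sectors is that of
B{\"o}r{\"o}czky~\cite{Bo} and Miyamoto, and a volume term attached to a
short return path already appears in the ``muffins'' of~\cite{KM,DS2}.
The new point is that we keep a remainder which accounts simultaneously
for all the short return paths and for all the volume far from the
boundary. We also use the drilling estimates of~\cite{HK,FPS}, Adams'
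cutting and pasting along thrice-punctured spheres~\cite{Ad}, and the
nets of J{\o}rgensen and Thurston.

Section~\ref{prelim:sec} collects the definitions and the results we
quote, and Section~\ref{local:sec} contains the local estimates. The
splitting and the well-ordering are proved in
Section~\ref{structure:sec}, and the statements on triangulations and
protoMom-structures in Section~\ref{trn:sec}. All $3$-manifolds are
orientable.

\section{Preliminaries and main definitions}\label{prelim:sec}

We begin by fixing the notation and stating the known facts on which we
rely.

\paragraph{Bordered manifolds} A \emph{bordered manifold} is a complete
finite-volume hyperbolic $3$-manifold $N$ with non-empty totally
geodesic boundary $\Sigma$. It is connected unless we say otherwise. It
may have toric cusps and, if $\Sigma$ is non-compact, annular ones. In
topological statements we tacitly truncate the cusps. The double of $N$
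along $\Sigma$ is denoted by $DN$. A \emph{return path} is an unoriented
geodesic arc meeting $\Sigma$ orthogonally at both ends. Put
$x(N)=-\chi(N)$, so that $\area(\Sigma)=4\pi x(N)$, and put
$\rho=v_8/4\pi=0.29156\ldots$

\begin{defn}
The \emph{excess} of $N$ is
$$E(N)=\vol(N)-v_8\,x(N)=\vol(N)-\rho\area(\Sigma).$$
We call $N$ \emph{octahedral} if it is tiled by regular ideal octahedra,
each with four pairwise non-adjacent faces on $\Sigma$.
\end{defn}

\paragraph{Walls} The universal cover $\Nt\subset\mathbb{H}^3$ is a
convex set bounded by a locally finite family of disjoint planes, which
we call \emph{walls}. Two walls at distance $0$ are \emph{tangent} at
infinity. Pairs of walls at positive distance correspond to return
paths. The \emph{depth} of a point is its distance from the boundary. In
the hyperboloid model each wall $\Pi$ has a unit normal $n$ with
$\langle p,n\rangle=\sinh d(p,\Pi)$ for $p\in\Nt$, and two walls at
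distance $\ell$ satisfy $\langle n,n'\rangle=-\cosh\ell$. We set
$$t_0=1/\sqrt3,\qquad h_0=\artanh t_0=0.6584\ldots$$

\begin{lemma}\label{walls:lem}
Suppose that $k$ distinct walls, at mutual distances $\ell_{ij}$, lie
within distance $h$ of a point $p\in\Nt$. Put $t=\tanh h$.
\begin{enumerate}
\item[(a)] If $k=3$ then $t\geqslant1/2$, that is, $h\geqslant\frac12\log3$.
\item[(b)] If $k=4$ then
$\sum_{i<j}(\cosh\ell_{ij}-1)\leqslant(12t^2-4)/(1-t^2)$. In particular,
$t\geqslant t_0$.
\item[(c)] If $h<\arsinh1=0.881\ldots$ then the gradients at $p$ of the
distances from these walls form pairwise obtuse angles. Hence they are
affinely independent and $k\leqslant4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_i$ be the distances and $u_i$ their gradients at $p$. Then
$n_i=-(\sinh h_i)p+(\cosh h_i)u_i$, whence
$$u_i\cdot u_j=\tanh h_i\tanh h_j-\frac{\cosh\ell_{ij}}{\cosh h_i\cosh h_j}
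\leqslant t^2-(1-t^2)\cosh\ell_{ij}\leqslant2t^2-1.$$
Expanding $|\sum u_i|^2\geqslant0$ gives (a) and (b). In case (c) we
have $2t^2<1$. An affine relation would express one vector $v$ as a
positive combination of each of two disjoint non-empty sets of $u_i$'s,
and then $v\cdot v<0$.
\end{proof}

\paragraph{Drilling} The complement of a union of disjoint simple closed
geodesics in a finite-volume hyperbolic $3$-manifold is
hyperbolic~\cite{Ko,Sa}. If the manifold is $DN$ and the union is
invariant under the reflection, then by Thurston's hyperbolization
theorem and Mostow rigidity the part of the complement lying in $N$ is
again a bordered manifold. We also recall that $0.104$ is a Margulis
number for every hyperbolic $3$-manifold~\cite{Me}.

\begin{thm}\label{drill:thm}\emph{(\cite{HK,FPS})}
Let $\gamma$ be a primitive closed geodesic of length
$\lambda\leqslant0.09$ in a finite-volume hyperbolic $3$-manifold $M$.
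Then $\gamma$ is simple and
$0<\vol(M\setminus\gamma)-\vol(M)\leqslant\pi\lambda$.
\end{thm}

This is obtained from the cited papers as follows. By
\cite[Theorem~5.1]{FPS} the cone angle along $\gamma$ can be decreased
from $2\pi$ to $0$, the tube radius staying at least $\artanh(1/\sqrt3)$.
For such radii the length of $\gamma$ is a non-decreasing function of
the angle \cite[Section~2]{HK}. Schl\"afli's formula then gives the
estimate.

\begin{lemma}\label{drill:lem}
Drilling a return path of length $\ell\leqslant0.045$ from $N$ gives a
bordered manifold $N'$ with one more annular cusp, the same toric cusps,
and
$$0<E(N')-\big(E(N)-v_8\big)\leqslant\pi\ell.$$
\end{lemma}

\begin{proof}
The double of the path has length $2\ell$, and it is primitive because
it runs once through each half of $DN$. Apply Theorem~\ref{drill:thm} to
it and note that $x(N')=x(N)+1$.
\end{proof}

\paragraph{Sequences of bounded volume} We use the
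J{\o}rgensen--Thurston theorem in the following form \cite[Chapters 5
and 6]{Th}, \cite[Chapter E]{BP}. A sequence of hyperbolic $3$-manifolds
of bounded volume has a subsequence $M_i$ obtained from one manifold $M$
by filling a fixed, possibly empty, set of cusps along slopes tending to
infinity. The cores of the fillings are precisely the primitive closed
geodesics of $M_i$ shorter than a fixed constant,
$\vol(M_i)\leqslant\vol(M)$, and $\vol(M_i)\to\vol(M)$.

\paragraph{Complexity} Matveev's complexity $c(Y)$ of a compact
$3$-manifold $Y$ with boundary is the least number of vertices of a
spine of $Y$ that embeds locally in a special polyhedron. We need three
of its properties (\cite{Mat}; see also \cite[Section~1]{Mar}).
\begin{enumerate}
\item[(c1)] Removing interior balls does not change $c$.
\item[(c2)] If $X$ is a component of $Y$ cut along an incompressible
surface, then $c(X)\leqslant c(Y)$.
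\item[(c3)] If $X$ is bordered with compact boundary, then $c(X)$ is the
least number of tetrahedra in an ideal triangulation of $X$.
\end{enumerate}
By counting the cells of the dual spine one sees that an ideal
triangulation of $X$ with $e$ edges has $x(X)+e$ tetrahedra.

\paragraph{ProtoMom-structures} Let $\Sigma$ be compact.
Following~\cite{Pe}, an \emph{internal protoMom-structure} on $N$ based
on $\Sigma$ is a connected submanifold $M$ built from a collar of
$\Sigma$ by attaching $1$- and $2$-handles, subject to three conditions.
Each $2$-handle has \emph{valence} $3$, that is, it runs three times
over the $1$-handles. Each $1$-handle is run over at least twice. The
complement of $M$ consists of solid tori and of collars of boundary
components of $N$. If there are $k$ $1$-handles, then there are
$x(N)+k$ $2$-handles.

\section{A local form of Miyamoto's inequality}\label{local:sec}

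Here we write the excess as an integral over $\Sigma$ and estimate it
piece by piece. The first outcome is the following inequality, in which
$D$ denotes the set of points of $N$ of depth greater than $h_0$.

\begin{thm}\label{ineq:thm}
For every bordered manifold $N$,
$$E(N)\ \geqslant\ \vol(D)+\pi\sum_\gamma\big(\log3-\ell(\gamma)\big),$$
where $\gamma$ ranges over the return paths of length
$\ell(\gamma)<\log3$.
\end{thm}

\subsection{Faces, octahedra and ramps}

\paragraph{Faces} Fix a wall $\Pi$ with normal $n$. Let $\Pi'$ be another
wall, at distance $\ell$ and with normal $n'$. The point
$p=(\cosh s)z+(\sinh s)n$ at height $s$ over $z\in\Pi$ satisfies
$\langle p,n\rangle\leqslant\langle p,n'\rangle$ if and only if
$$\tanh s\leqslant a(z):=\frac{\langle z,n'\rangle}{1+\cosh\ell}.$$
Put $m=\tanh(\ell/2)$. The component of $n'$ orthogonal to $n$ has
square $-\sinh^2\ell$. So for $\ell>0$ we have
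$a(z)=m\cosh d(z,o)$, where $o$ is the foot of the common perpendicular.
In this case we let $\sigma=\varphi/m$, where $\varphi$ is the angle
about $o$. For $\ell=0$ we have $a=1/y$ in suitable upper half-plane
coordinates $(\sigma,y)$ on $\Pi$, with the point of tangency $o$ at
infinity. In both cases we call $o$ the \emph{centre} and $\sigma$ the
\emph{direction}, and the area element of $\Pi$ is $dA=da\,d\sigma$.

Let $\tau(z)$ be the infimum of $1$ and of the numbers $a(z)$ for all
$\Pi'\neq\Pi$. The normal ray from $z$ meets the cut locus of the
boundary at height $\artanh\tau(z)$. Therefore
$$E(N)=\int_\Sigma\big(F(\tau)-\rho\big)\,dA,\quad\text{where}\quad
F(t)=\int_0^{\artanh t}\cosh^2s\,ds.$$
As the volume is finite, $\tau<1$ almost everywhere. Where $\tau<1$, it
is locally the minimum of finitely many functions $a$.

The \emph{face} of the ordered pair $(\Pi,\Pi')$ is the convex set
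$Q=\{a=\tau\}\subset\Pi$. The faces tile $\Pi$ up to a null set. The
stabilizer of $(\Pi,\Pi')$ in $\pi_1(N)$ is trivial if $\ell>0$, and it
acts by translations in $\sigma$ if $\ell=0$. Integrals over a face are
always taken modulo this stabilizer, so that their sum over the orbits
of pairs is the integral over $\Sigma$. No deck transformation exchanges
two walls at positive distance, so a return path gives two orbits.

A \emph{vertex} is a point of $\Nt$ with at least four nearest walls.
Its \emph{feet} are its projections to these walls. Where $a<1$, the
boundary of $Q$ is locally polygonal, the points of the cut locus over
it have at least three nearest walls, and its corners are feet of
vertices. By Lemma~\ref{walls:lem}, $a\geqslant1/2$ on $\partial Q$, and
every vertex has depth at least $h_0$.

Suppose that $m<1/2$, that is, $\ell<\log3$. We claim that
$Q\supset\{a<1/2\}$. Join $\Pi$ to $\Pi'$ by a segment shorter than
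$\log3$ that is invariant under the reflection exchanging them. By
Lemma~\ref{walls:lem}(a) the nearest walls to its midpoint are $\Pi$ and
$\Pi'$. Thus $Q$ meets the connected set $\{a<1/2\}$, which misses
$\partial Q$, and the claim follows. Hence $Q$ is described by
inequalities $a\leqslant T(\sigma)$, with $1/2\leqslant T\leqslant1$.
For the sector $Q_J$ of $Q$ given by a set $J$ of directions we get
\begin{equation}\label{sector:eq}
\int_{Q_J}\big(F(\tau)-\rho\big)\,dA=\int_J\big(G(T(\sigma))-G(m)\big)\,d\sigma,
\end{equation}
where, since $2F(t)=\artanh t+t/(1-t^2)$,
$$G(t):=\int_0^t(F-\rho)=t\left(\tfrac12\artanh t-\rho\right).$$
We record that $F(0.3)-\rho>0.028$, so that $G$ increases on $[0.3,1)$,
that $G(t_0)>0.0217$, and that
$\beta:=-G(1/2)=\frac12(\rho-\frac14\log3)$ is positive. For $m<1/2$,
\begin{equation}\label{centre:eq}
-G(m)=m\left(2\beta+\frac{\log3-\ell}4\right)\geqslant4\beta m^2+\frac m4(\log3-\ell).
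\end{equation}

\paragraph{Ramps} Let $Q$ be a face with $m<1/2$. A \emph{ramp} is a
segment of $\partial Q$ that starts at the point of its supporting line
where $a$ is least. The value $T_1\geqslant1/2$ of $a$ at this point is
the \emph{base} of the ramp, and the value at the other end is its
\emph{height}. Parametrize the ramp by $w=(T_1^{-2}-T^{-2})^{1/2}$. If
$m=0$ then $w$ is the difference of the coordinates $\sigma$. If $m>0$,
the identity $\cos\varphi=\tanh r_1/\tanh r$ for right triangles gives
$\tan\varphi=mw/\kappa$, where $\kappa^2=1-m^2/T_1^2$ and $\varphi$ is
measured from the initial point. In both cases
\begin{equation}\label{weight:eq}
d\sigma=\frac1\kappa\cdot\frac{dw}{1+m^2w^2/\kappa^2},\qquad\kappa^2\geqslant1-4m^2.
\end{equation}

\paragraph{Octahedra} Consider four mutually tangent walls, and ignore
all the others for a moment. The six points of tangency span a regular
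ideal octahedron $O$, whose centre is at distance $h_0$ from each of the
four walls. Four faces of $O$ lie on the walls. Each of the other four,
which we call the \emph{free triangles}, is orthogonal to three walls,
and its centre is at distance $\frac12\log3$ from them. By symmetry, $O$
is tiled by $24$ congruent prisms. Each is swept by the normal segments
over the sector of a ramp with $m=0$, base $1/2$ and height $t_0$. Since
$\vol(O)=v_8=\rho\cdot4\pi$, the integral \eqref{sector:eq} vanishes for
such a sector, that is,
\begin{equation}\label{zero:eq}
\int_0^1G\big((4-w^2)^{-1/2}\big)\,dw=0.
\end{equation}

Call a vertex of $\Nt$ \emph{regular} if its nearest walls are four
mutually tangent ones, so that it is the centre of such an $O$. Along
the segment from it to the centre of a free triangle, the distance to
three of the walls decreases from $h_0$. By Lemma~\ref{walls:lem}(b) no
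other wall becomes as close. So the $24$ ramps are actual ramps of faces
of $\Nt$, and we call them \emph{octahedral}. By convexity their sectors
lie in these faces, and hence $O\subset\Nt$. Distinct regular vertices
give non-overlapping ramps, so their octahedra have disjoint interiors.
As the free triangles are orthogonal to the walls, two of them either
coincide or are disjoint.

\begin{defn}
The \emph{core} $K$ of $N$ is the closure of the complement in $N$ of
the octahedra of all the regular vertices.
\end{defn}

Thus $K$ is bounded by part of $\Sigma$ and by disjoint free triangles,
and
\begin{equation}\label{core:eq}
E(N)=\int_{K\cap\Sigma}\big(F(\tau)-\rho\big)\,dA=\vol(K)-\rho\area(K\cap\Sigma).
\end{equation}

\subsection{Estimates along the ramps}

\begin{lemma}\label{cover:lem}
Let $t_0\leqslant t<1$, and suppose that every vertex of depth less than
$\artanh t$ is regular. If $Q$ is a face with $m<1/2$, then the part of
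$\partial Q$ where $a<t$ is covered by non-overlapping ramps, each of
which is octahedral or has height $t$.
\end{lemma}

\begin{proof}
Cut this part of $\partial Q$ at the feet of the vertices. Each piece is
an interval in a line, along which $a$ has the form
$c_1e^s+c_2e^{-s}$ with $c_1,c_2\geqslant0$. Since $1/2\leqslant a<t$ on
it, the interval is bounded. At each end either $a=t$, or we are at the
foot of a regular vertex, where both edges of $Q$ are octahedral ramps.
In both cases $a$ increases towards that end. So the minimum of $a$ is
interior and divides the interval into two ramps as required.
\end{proof}

\begin{lemma}\label{ramp:lem}
Let $t_0\leqslant t<1$ and $m<1/2$, and put
$$b=(4-t^{-2})^{1/2}\geqslant1,\qquad\eta=(1-1/b)\,G(t_0),\qquad
\theta=\frac{1-4m^2}{1-4m^2+m^2b^2}.$$
Then the mean of $G(T)$ with respect to $d\sigma$ over a ramp of height
$t$ is at least $\theta\eta-(1-\theta)\beta$.
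\end{lemma}

\begin{proof}
On the ramp, $w$ ranges over $[0,w_1]$ with
$w_1^2=T_1^{-2}-t^{-2}\leqslant b^2$. Writing $w=w_1s$, we have
$$T^{-2}=t^{-2}+w_1^2(1-s^2)\leqslant4-b^2s^2.$$
As $G$ increases on $[1/2,1)$, equation \eqref{zero:eq} gives
$$\frac1{w_1}\int_0^{w_1}G(T)\,dw\geqslant\frac1b\int_0^bG\big((4-w^2)^{-1/2}\big)\,dw\geqslant\eta.$$
By \eqref{weight:eq}, $d\sigma$ is proportional to $\psi(w)\,dw$ for a
function $\psi$ with $\theta\leqslant\psi\leqslant1$. Moreover
$G(T)\geqslant-\beta$ and $0\leqslant\psi-\theta\leqslant(1-\theta)\psi$.
Therefore
$$\int G(T)\psi=\theta\int G(T)+\int G(T)(\psi-\theta)
\geqslant\theta\eta w_1-(1-\theta)\beta\int\psi,$$
and it remains to note that $w_1\geqslant\int\psi$ and $\eta\geqslant0$.
\end{proof}

\paragraph{Proof of Theorem~\ref{ineq:thm}} Put
$\widehat F=\min\{F,F(t_0)\}$ and
$\widehat G(t)=\int_0^t(\widehat F-\rho)$. Then
$$E(N)-\vol(D)=\int_\Sigma\big(\widehat F(\tau)-\rho\big)\,dA,$$
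and \eqref{sector:eq} holds with $\widehat F,\widehat G$ in place of
$F,G$. The function $\widehat G$ equals $G$ on $[0,t_0]$ and is positive
on $[t_0,1]$.

On a face with $m\geqslant1/2$ the integrand is positive. Let $m<1/2$.
No vertex has depth less than $h_0$, so by Lemma~\ref{cover:lem} the
directions with $T<t_0$ are covered by ramps of height $t_0$. For these
$b=1$ and $1-\theta=m^2/(1-3m^2)\leqslant4m^2$. By
Lemma~\ref{ramp:lem}, the mean of $\widehat G(T)$ over each of them is
at least $-4\beta m^2$. In all the other directions $\widehat G(T)>0$.
By \eqref{centre:eq}, the face contributes at least
$\frac m4(\log3-\ell)\int d\sigma$. This is zero if $m=0$. If $m>0$ then
$\int d\sigma=2\pi/m$, and we get $\frac\pi2(\log3-\ell)$. Each return
path has two faces, so the theorem follows.\finedimo

\paragraph{Manifolds without short return paths} The same two lemmas
bound the size of the core.

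\begin{prop}\label{core:prop}
Let $0<\varepsilon\leqslant1$. If $N$ has no return path shorter than
$\varepsilon$, then its core $K$ satisfies
$$\area(K\cap\Sigma)\leqslant\frac{625}{\varepsilon^2}\,E(N),\qquad
\vol(K)\leqslant\frac{200}{\varepsilon^2}\,E(N).$$
\end{prop}

\begin{proof}
Let $u=\cosh\varepsilon-1$, so that
$\varepsilon^2/2\leqslant u<0.544$, and define $t$ by
$(12t^2-4)/(1-t^2)=u$. By Lemma~\ref{walls:lem}(b,c), a vertex of depth
less than $\artanh t$ has exactly four nearest walls, at mutual
distances less than $\varepsilon$. They are therefore tangent, and the
vertex is regular. So Lemma~\ref{cover:lem} applies. We have
$b^2=1+2u/(4+u)\leqslant1.24$ and
$$1-\frac1b=\frac{b^2-1}{b(b+1)}\geqslant\frac{\varepsilon^2}{10.8},
\qquad\text{whence}\qquad0.82\,\eta\geqslant\frac{\varepsilon^2}{625}.$$

We show that on each face, deprived of its octahedral sectors, the mean
of $F(\tau)-\rho$ is at least $\varepsilon^2/625$. If $m\geqslant0.3$
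this holds pointwise. Let $m<0.3$, so that $1-\theta\leqslant2m^2$ and
$\theta\geqslant0.82$. By Lemma~\ref{ramp:lem} and \eqref{centre:eq},
the mean of $G(T)-G(m)$ over a ramp of height $t$ is at least
$0.82\,\eta$. In the directions with $T\geqslant t$ we have
$G(T)-G(m)\geqslant G(t_0)\geqslant\eta$. The area of a sector $Q_J$ is
$\int_J(T-m)\,d\sigma\leqslant\int_Jd\sigma$, so \eqref{sector:eq} gives
the claim. Both inequalities now follow from \eqref{core:eq}, because
$625\rho+1<200$.
\end{proof}

\begin{cor}\label{gap:cor}
A bordered manifold is either octahedral, and then has excess $0$, or it
has excess at least $1/50$.
\end{cor}

\begin{proof}
If some return path is shorter than $1$, then
$E(N)\geqslant\pi(\log3-1)>0.3$ by Theorem~\ref{ineq:thm}. Otherwise we
apply Proposition~\ref{core:prop} with $\varepsilon=1$. Each octahedron
occupies area $4\pi$ in $\Sigma$, so $\area(K\cap\Sigma)$ is a multiple
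of $4\pi$. Either $K$ is empty or $E(N)\geqslant4\pi/625>1/50$.
\end{proof}

\section{Cores and the set of excesses}\label{structure:sec}

We now combine the local estimates with drilling, first to describe the
manifolds of given excess and then to study the values that the excess
takes.

\subsection{Splitting off the octahedra}

\begin{thm}\label{structure:thm}
Every bordered manifold $N$ contains $k\leqslant E(N)/3.5$ disjoint
properly embedded arcs whose complement is a bordered manifold that
splits, along disjoint geodesic ideal triangles orthogonal to its
boundary, into regular ideal octahedra and a core $K$ with
$$\vol(K)\leqslant10^5\,E(N).$$
The arcs and the core also satisfy $E(N)\leqslant kv_8+\vol(K)$.
\end{thm}

\begin{proof}
As long as there is a return path shorter than $0.045$, drill it and
pass to the geometric structure of the complement. By
Lemma~\ref{drill:lem} each step lowers the excess by more than $3.5$ and
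by less than $v_8$. Since the excess is never negative, the process
stops after $k\leqslant E(N)/3.5$ steps, at a manifold $N^\circ$ with
$E(N)-kv_8\leqslant E(N^\circ)\leqslant E(N)$. By
Proposition~\ref{core:prop} with $\varepsilon=0.045$, the core of
$N^\circ$ has volume at most $10^5E(N^\circ)$. By \eqref{core:eq} it has
volume at least $E(N^\circ)$.
\end{proof}

Thus $E(N)$ is comparable to $k+\vol(K)$. The number of octahedra,
which grows with the genus, plays no role.

\paragraph{Closing up the core} In the rest of this section and up to
Corollary~\ref{uniform:cor}, auxiliary bordered manifolds may be
disconnected or empty. The excess is additive over the components. We
denote by $\nu(N)$ the number of toric cusps of $N$.

\begin{lemma}\label{close:lem}
If $K$ is the core of $N$, there is a bordered manifold $\widehat K$
with $\vol(\widehat K)=\vol(K)$, $E(\widehat K)=E(N)$ and
$\nu(\widehat K)=\nu(N)$.
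\end{lemma}

\begin{proof}
Each octahedron has four free triangles, and those not lying on $K$ are
matched in pairs. So $K$ has an even number of free triangles. Glue them
in pairs by orientation-reversing isometries. They are orthogonal to
$\Sigma$, so the result $\widehat K$ has geodesic boundary.

To check completeness, choose in each annular cusp of $N$ a
horospherical section of one and the same small width $w$. It meets $K$
in a flat annulus or in flat rectangles, each with two sides on $\Sigma$
and two sides of length $w$ on free triangles. The gluings match these
sides, so the rectangles close up into horospherical annuli. Hence
$\widehat K$ is complete and has the same toric cusps as $N$. Its excess
is given by \eqref{core:eq}.
\end{proof}

Each cusp contains a definite amount of volume. So
Theorem~\ref{structure:thm} and Lemma~\ref{close:lem} give a universal
constant $C_0$ such that
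\begin{equation}\label{cusps:eq}
\nu(N)\leqslant C_0\,E(N).
\end{equation}

\subsection{Well-ordering}

\begin{thm}\label{order:thm}
The set of the excesses of all bordered manifolds is well-ordered, of
order type $\omega^\omega$.
\end{thm}

The proof depends on a compactness statement in which no bound on the
volume is assumed.

\begin{lemma}\label{compact:lem}
Let $N_i$ be bordered manifolds of bounded excess. After passing to a
subsequence, there exist an integer $j\geqslant0$ and a bordered
manifold $N_\infty$ such that
$$E(N_i)\leqslant E(N_\infty)+jv_8,\qquad E(N_i)\to E(N_\infty)+jv_8,$$
and either $E(N_i)$ is constant or $j+\nu(N_\infty)>\nu(N_i)$ for all
$i$.
\end{lemma}

\begin{proof}
We pass to subsequences without further notice. If the $N_i$ have return
paths whose lengths tend to $0$, we drill one from each, and we repeat
this as long as possible. By Lemma~\ref{drill:lem} we stop after
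finitely many steps, say $j$. We obtain manifolds $N_i'$ with no return
path shorter than a fixed $\varepsilon>0$, with $\nu(N_i')=\nu(N_i)$,
and with
$$E(N_i)=E(N_i')+jv_8-\delta_i,\qquad0\leqslant\delta_i\to0.$$
If $j=0$ then $\delta_i=0$. Let $\widehat K_i$ be obtained by closing up
the core of $N_i'$. By Proposition~\ref{core:prop} these manifolds have
bounded volume. We may then assume that $x(\widehat K_i)$,
$\nu(\widehat K_i)$ and the number of components are constant.

Applying the J{\o}rgensen--Thurston theorem to each component, we may
assume that the $D\widehat K_i$ are fillings of one manifold $M$ along
slopes tending to infinity. The reflection of $D\widehat K_i$ preserves
the union of the short geodesics, so it restricts to an
orientation-reversing involution of $M$. By Mostow rigidity we may
assume that its homotopy class does not depend on $i$. If it maps a cusp
to itself, it preserves only two slopes on that cusp. It also preserves
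the collection of the filling slopes, and these tend to infinity. Hence
no filled cusp is mapped to itself, and the cores of the fillings are
disjoint from $\partial\widehat K_i$.

Let $N_\infty$ be $\widehat K_1$ with the cores lying in it removed. It
is a bordered manifold with double $M$, and
$x(N_\infty)=x(\widehat K_i)$. So $E(N_i')=E(\widehat K_i)$ is at most
$E(N_\infty)$ and converges to it. Finally,
$\nu(N_\infty)\geqslant\nu(N_i)$, and equality holds only if no cusp is
filled. If in addition $j=0$, then $E(N_i)=E(N_\infty)$.
\end{proof}

\paragraph{Proof of Theorem~\ref{order:thm}} For an integer
$r\geqslant0$ let $\mathcal F_r$ be the set of the numbers $E(N)+jv_8$,
where $N$ is bordered, $j\geqslant0$ is an integer, and
$j+\nu(N)\geqslant r$. In a bounded sequence of distinct elements of
$\mathcal F_r$ we may assume that $j$ is constant. By
Lemma~\ref{compact:lem}, a subsequence then converges from below to an
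element of $\mathcal F_{r+1}$. Hence $\mathcal F_0$ is closed and
well-ordered, and its $r$-th derived set is contained in $\mathcal F_r$.
By \eqref{cusps:eq}, a given bounded interval misses $\mathcal F_r$ for
large $r$. So each bounded part of $\mathcal F_0$ has order type less
than $\omega^\omega$, and the type of $\mathcal F_0$ is at most
$\omega^\omega$.

Conversely, for each $r$ there is a connected bordered manifold with $r$
toric cusps~\cite{FMP1}. Filling one cusp along long slopes does not
change $\chi$, and it gives volumes that converge to the original one
strictly from below. Filling the cusps one at a time, we get a set of
excesses of order type at least $\omega^r$.\finedimo

\paragraph{The bottom of the spectrum} Miyamoto \cite[Theorem~5.4]{Mi}
proved that the least volume $V_g$ of a compact bordered manifold with
connected boundary of genus $g$ is that of $g$ regular truncated
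tetrahedra with dihedral angles $\pi/3g$. In particular $V_g<gv_8$.

\begin{cor}\label{uniform:cor}
There is $\delta>0$ such that, for every $g\geqslant2$, no compact
bordered manifold with connected boundary of genus $g$ has volume in the
interval $(V_g,V_g+\delta)$.
\end{cor}

\begin{proof}
Let $N$ be such a manifold with $\vol(N)<V_g+1/100$. Then
$E(N)<v_8+1/100$. Suppose that $N$ has a return path shorter than
$1/400$. Drilling it gives a manifold of excess less than $1/50$, which
by Corollary~\ref{gap:cor} consists of $g$ octahedra. It has a single
annular cusp, so $N$ has an ideal triangulation with $g$ tetrahedra and
one edge. This triangulation is realized by regular truncated tetrahedra
with angles $\pi/3g$, and $\vol(N)=V_g$.

Suppose that there is no such path. No two walls are tangent, so $N$ is
its own core, and Proposition~\ref{core:prop} bounds $g$ by a universal
constant. For each of these finitely many genera the volumes are
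well-ordered, so there is a gap above $V_g$.
\end{proof}

\section{Ideal triangulations and\\ internal protoMom-structures}\label{trn:sec}

Throughout this section $N$ is a connected bordered manifold with
compact boundary $\Sigma$, possibly with toric cusps. We prove the
announced form of the complexity conjecture and then translate it into
the language of Mom-structures.

\subsection{The number of edges}

\begin{defn}
We denote by $e(N)$ the least number of edges in an ideal triangulation
of a bordered manifold from which $N$ is obtained by Dehn filling some
toric cusps (possibly none).
\end{defn}

\begin{thm}\label{edges:thm}
There is a universal constant $C$ such that
$$E(N)/v_8\leqslant e(N)\leqslant C\,E(N).$$
\end{thm}

The lower bound is a standard argument, and the content of the theorem
is the upper one. To prove it we keep the shallow part of the cut locus,
where the number of vertices can be counted with no loss, and we replace
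the deep part by the cells of a net.

\paragraph{Shallow vertices} Call a vertex \emph{shallow} if its depth
is less than $0.69$.

\begin{lemma}\label{shallow:lem}
The number $n$ of shallow vertices in $N$ is at most $x(N)+4E(N)$.
\end{lemma}

\begin{proof}
Let $k$ be the number of return paths shorter than $1$. By
Theorem~\ref{ineq:thm}, $k\leqslant4E(N)$. Since $\tanh^2(0.69)<0.358$,
Lemma~\ref{walls:lem}(b,c) shows that a shallow vertex has exactly four
nearest walls, at mutual distances less than $1$. These distances are
positive because $\Sigma$ is compact. So the shallow vertices have $4n$
distinct feet on $\Sigma$, and at each foot there meet three of the $2k$
faces of the return paths shorter than $1$.

Join each foot to the centres of its three faces by segments. We get a
bipartite graph embedded in $\Sigma$, with $2k+4n$ nodes and $12n$
edges. No complementary disc is a bigon, since it would lift to a wall
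and give two distinct segments with the same ends. So each complementary
disc has at least four sides, and there are at most $24n/4=6n$ of them.
The other regions have non-positive Euler characteristic. Hence
$$-2x(N)=\chi(\Sigma)\leqslant(2k+4n)-12n+6n,$$
that is, $n\leqslant x(N)+k$.
\end{proof}

\paragraph{Thin parts} Call a point of $N$ \emph{thin} if it lies on an
essential loop shorter than $0.03$.

\begin{lemma}\label{thin:lem}
If a non-trivial $\gamma\in\pi_1(N)$ moves $p\in\Nt$ by less than
$0.03$, and a wall $\Pi$ lies within distance $1$ of $p$, then $\gamma$
is loxodromic with axis in $\Pi$. In particular, a thin point has at
most one wall within distance $1$.
\end{lemma}

\begin{proof}
Let $q\in\Pi$ be within distance $1$ of $p$. Then
$\sinh\frac12d(q,\gamma q)\leqslant e\sinh\frac12d(p,\gamma p)$, so
$\gamma$ moves $q$ by less than $0.1$. The same holds for the conjugate
of $\gamma$ by the reflection in $\Pi$, and this conjugate belongs to
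$\pi_1(DN)$. By the Margulis lemma the reflection preserves the set of
fixed points of $\gamma$ at infinity. As $\Sigma$ is compact, $\gamma$
is not parabolic. Its axis is then contained in $\Pi$ or orthogonal to
it, and the second case is impossible because the axis lies in $\Nt$.
\end{proof}

So the thin part of $N$ consists of toric cusps, of tubes at distance at
least $1$ from $\Sigma$, and of half-tubes about geodesics in $\Sigma$.
Their closures are disjoint. Fix a universal $\varepsilon_1<0.03$ such
that these tubes and half-tubes have radius greater than $1$ whenever
their core is shorter than $\varepsilon_1$, see~\cite{Me}. Let $X$ be
obtained from $N$ by removing the thin cusps, and the tubes and
half-tubes with core shorter than $\varepsilon_1$. Let $L$ be the union
of the cores of the removed tubes, those of the half-tubes not included.

Removing a half-tube does not change the topology. Hence $X$ is
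homeomorphic to the exterior of $L$, which carries a bordered structure
and has $N$ as a Dehn filling. Moreover, no essential loop of $N$
shorter than $\varepsilon_1$ passes through a point of $X$.

\paragraph{A spine with few vertices} The main step is the following.

\begin{prop}\label{spine:prop}
There is a universal constant $C$ such that
$c(X)\leqslant x(N)+C\,E(N)$.
\end{prop}

\begin{proof}
\emph{(1) The net.} Let $Z$ be the set of points of $X$ of depth at
least $0.68$. Put $r=\varepsilon_1/5$, and choose a maximal
$r$-separated set $p_1,\ldots,p_s$ in $Z$. The balls $B(p_i,r/2)$ are
embedded, disjoint, and contained in $D$. By Theorem~\ref{ineq:thm},
\begin{equation}\label{net:eq}
s\leqslant E(N)/\vol B(r/2).
\end{equation}
Choose $R\in(0.68,0.69)$ and $r_i\in(r,2r)$. Let $Y$ be the union of the
closed $R$-neighbourhood of $\Sigma$ and of the closed balls
$\overline B(p_i,r_i)$. Then $Y$ is compact and connected, it contains
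$X$, and it misses $L$.

\emph{(2) The polyhedron.} Consider the following functions on $\Nt$:
\begin{itemize}
\item $f_\Pi=\sinh d(\cdot,\Pi)$ for each wall $\Pi$;
\item $f_q=\sinh R\cdot\cosh d(\cdot,q)/\cosh r_i$ for each lift $q$ of each $p_i$;
\item the constant $\sinh R$.
\end{itemize}
All are restrictions of affine functions on Minkowski space. Call one of
them \emph{active} at a point if it realizes the minimum of the family
there. Note that $f_q$ can only be active in $\overline B(q,r_i)$. Let
$P\subset Y$ be the image of the set where at least two functions are
active.

For almost every choice of $R$ and of the $r_i$, the differentials of
the active functions are affinely independent at every point. For the
functions $f_\Pi$ alone this is Lemma~\ref{walls:lem}(c). To add the
constant it suffices, by Sard's theorem, to choose $R$ as a regular
value of the depth on each of the countably many manifolds of points
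with a given set of nearest walls. Finally, two lifts of the same $p_i$
are never active at the same point, because $4r<\varepsilon_1$. So each
active $f_q$ depends on its own parameter $r_i$, with non-zero
derivative, and the parametric transversality theorem applies.

With such a choice $Y$ is a manifold, and $P$ is locally modelled on a
special polyhedron. The vertices of $P$ are the points where four
functions are active.

\emph{(3) The complement of $P$.} Along a normal ray from $\Pi$ we have
$f_\Pi=\sinh h$, where $h$ is the height. Any other non-constant
function of the family has the form $c_1\cosh h+c_2\sinh h$ with
$c_1>0$. So the set where only $f_\Pi$ is active meets each normal ray
in an initial interval, whose length varies continuously. These sets
give an open collar of $\Sigma$. The set where only $f_q$ is active is
convex and embeds in $N$, so it is empty or an open ball. The set where
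only the constant is active gives $N\setminus Y$.

Let $Y^+$ be $Y$ with a thin collar of its frontier added inside
$N\setminus L$. Then $Y^+\setminus P$ consists of an open collar of
$\partial Y^+$ and of open balls. By (c1), $c(Y^+)$ is at most the
number of vertices of $P$.

\emph{(4) Counting the vertices.} If four walls are active we have a
shallow vertex, and Lemma~\ref{shallow:lem} applies.

Three walls and the constant cannot be active together. Indeed, such a
point has depth $R$ and is not thin, by Lemma~\ref{thin:lem}. So it lies
in $Z$, hence in some open ball $B(p_i,r_i)$, where the constant is not
active.

At every other vertex some $f_q$ is active. The walls active in
$\overline B(q,2r)$ lie within $R+2r<\arsinh1$ of $q$, so there are at
most four of them. The functions $f_{q'}$ active there have $q'$ within
$4r$ of $q$. As the points $q'$ are $r$-separated, their number is
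universally bounded. Four functions that are active at a vertex agree
precisely on an affine line of Minkowski space, which meets the
hyperboloid at most twice. So each $p_i$ accounts for a universally
bounded number of vertices. By \eqref{net:eq} we conclude that
$c(Y^+)\leqslant x(N)+C\,E(N)$.

\emph{(5) Cutting.} Shrink $X$ slightly, so that it lies in the interior
of $Y^+$. Its boundary is $\pi_1$-injective in $N\setminus L$, and
therefore in $Y^+$. By (c2), $c(X)\leqslant c(Y^+)$.
\end{proof}

\paragraph{Proof of Theorem~\ref{edges:thm}} Since $x(X)=x(N)$,
Proposition~\ref{spine:prop} and (c3) give an ideal triangulation of $X$
with $c(X)-x(N)\leqslant C\,E(N)$ edges.

For the lower bound we argue as in~\cite{CFMP}. Let $N$ be a filling of
a bordered manifold $X'$ that has an ideal triangulation with $e$ edges,
hence with $x(N)+e$ tetrahedra. Let $W$ be the double of $X'$ along its
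whole boundary, tori included. Replacing each truncated tetrahedron by a
regular ideal octahedron, we see that the complement in $W$ of the
doubled edges is hyperbolic, of volume $2v_8(x(N)+e)$. Cutting $W$ along
the tori gives $DX'$, of which $DN$ is a filling. The simplicial volume
is additive along incompressible tori and does not increase under
filling~\cite{Th}. Hence
$2\vol(N)\leqslant2\vol(X')\leqslant2v_8(x(N)+e)$, that is,
$E(N)\leqslant v_8e$.\finedimo

\begin{rem}
The constant $v_8$ is optimal, as Miyamoto's minimizers have $e(N)=1$
and excess tending to $v_8$. Note also that the complement of the edges
of an ideal triangulation is a handlebody. So a compact $N$ with
connected boundary of genus $g$ has Heegaard genus at most
$g+e(N)\leqslant g+C\,E(N)$. This is an analogue in every genus, with a
non-explicit constant, of the theorems of~\cite{DS1,DS2}.
\end{rem}

\subsection{From a triangulation to a protoMom-structure}

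\begin{cor}\label{mom:cor}
There is a universal constant $C'$ such that $N$ has an internal
protoMom-structure based on $\Sigma$ with at most $C'E(N)$ $1$-handles
and at most $x(N)+C'E(N)$ $2$-handles.
\end{cor}

\begin{proof}
We adapt the thickening construction of \cite[Section~2]{Pe}, so as to
allow ideal vertices on tori. Let $X\subset N$ realize $e=e(N)$, and
decompose it into truncated tetrahedra. The tori of $\partial X$ are
triangulated with $v\leqslant2e$ vertices, $3v$ edges and $2v$
triangles. Thicken the union of $\Sigma$ and of the $2$-skeleton. We get
a handle structure based on $\Sigma$ with $v$ $0$-handles and $e+3v$
$1$-handles, whose complement consists of balls, solid tori and collars
of boundary components of $N$. The $2$-cells that miss the tori give
$2$-handles of valence $3$. The others are at most $5v$ in number and
have valence at most $6$.

Cancel the $0$-handles along a forest of edges joining each of them to
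$\Sigma$ by a unique path. This affects only the $2$-cells that meet the
tori. None of them gets valence $0$. Indeed, a closed path in a forest
traverses each edge an even number of times, whereas the boundary of a
$2$-cell either has three edges outside $\Sigma$, or traverses some edge
on a torus exactly once.

We can raise a positive valence by $2$, by isotoping the attaching curve
so that one of its passages over a $1$-handle becomes a zigzag of three
passages. We can also cut a $2$-handle of valence $k\geqslant4$ into
$k-2$ handles of valence $3$, using $k-3$ new $1$-handles. In this way
all the $2$-handles get valence $3$, and there are at most
$e+3v+15v\leqslant37e$ $1$-handles.

We now apply the first available operation in the following list, for as
long as possible.
\begin{enumerate}
\item[(i)] If a complementary piece is a ball, delete a $2$-handle
adjacent to it. There is one, since $\Sigma$ has no spherical
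components. The ball either merges with another piece or becomes a solid
torus.
\item[(ii)] If a $1$-handle is run over exactly once, cancel it with the
corresponding $2$-handle.
\item[(iii)] If a $1$-handle is not run over at all, delete it.
\end{enumerate}
In case (iii) the belt circle of the handle lies on a torus bounding a
complementary piece. It is essential there. Otherwise the cocore would
extend to a sphere with components of $\Sigma$ on both sides, whereas
$N$ is irreducible. So after the deletion the torus becomes a sphere,
and by irreducibility the piece it bounds is a ball.

Each operation lowers the number of handles, preserves the valences of
the remaining $2$-handles, and leaves complementary pieces of the three
types above. We therefore end with an internal protoMom-structure having
at most $37e(N)$ $1$-handles, and Theorem~\ref{edges:thm} applies.
\end{proof}

\begin{rem}
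Except for the constant $v_8$ in Theorem~\ref{edges:thm}, our constants
are not claimed to be optimal, and we have not computed $C$ or $\delta$.
In particular, the results above do not identify the second smallest
compact manifold of genus $2$, for which the census~\cite{FMP2} suggests
a volume of about $7.1$. By Theorem~\ref{order:thm} there is a least
positive excess. Determining it, and the cores that realize it, seems
the natural next problem.
\end{rem}

\end{document}
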